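\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\dd}{\mathrm d}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\sQ}{{}^*\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\E}{\mathcal E}
\newcommand{\cut}{\mathfrak c}

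\title[Fewnomial bounds in positive characteristic]{A valuation inequality and fewnomial bounds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Khovanskii's fewnomial theorem over $\F_q((t))$. A system of polynomials in $n$ variables involving $m$ monomials has at most $q^C$ isolated roots with non-zero coordinates, where $C$ depends only on $n$, $m$ and the characteristic $p$. For one variable this is a theorem of Poonen. For two or more, the existence of any bound independent of the degrees was an open problem, recorded by Phillipson and Rojas. The bound holds over every field of characteristic $p$ that has a valuation with residue field $\F_q$. We deduce it from a statement about arbitrary valued fields of characteristic $p$: the isolated roots have a bounded number of valuation vectors. The main step is an inequality of Ax--Schanuel type for valued fields with a group of non-standard Frobenius automorphisms.
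\end{abstract}

\maketitle

\section{Introduction}

A system of Laurent polynomials is called \emph{$m$-sparse} if at most $m$ distinct monomials occur in it. By a \emph{root} we mean a common zero with non-zero coordinates, counted without multiplicity. A root is \emph{isolated} if it is an isolated point of the zero set over the algebraic closure. Non-degenerate roots, where the Jacobian has rank equal to the number of variables, are isolated. Khovanskii's extension of Descartes' rule bounds the number of real roots with no reference to degrees.

\begin{fact}[Khovanskii \cite{Kho}]
An $m$-sparse system of $n$ real polynomials in $n$ variables has at most $2^{\binom m2}(n+1)^m$ non-degenerate positive roots.
\end{fact}

Rojas \cite{Roj01,Roj04} proved bounds of this kind over finite extensions of $\Q_p$. For the local fields of positive characteristic, Poonen found the exact answer in one variable.

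\begin{fact}[Poonen \cite{Poo}]\label{fact:poonen}
A polynomial in $\F_q((t))[x]$ with $k+1$ terms has at most $q^k$ non-zero roots in $\F_q((t))$, and this is attained.
\end{fact}

In several variables, Avenda\~no and Ibrahim \cite{AI} bound the number of roots of \emph{regular} systems, for which Hensel's lemma reduces the count to binomial systems over the residue field. The general case remained open. Phillipson and Rojas write $Y_L(n,k)$ for the supremum of the number of non-degenerate roots with all leading digits equal to $1$, taken over $(n+k)$-sparse $n\times n$ systems over a local field $L$. They record in \cite[Section 1.2]{PR} that it is unknown whether $Y_{\F_q((t))}(n,k)$ is finite for $n\geq2$. We show that it is.

\begin{main}[Special case of Theorem \ref{thm:roots}]\label{main:1}
For every prime $p$ and all $n,m$ there is $C=C(p,n,m)$ such that, for every power $q$ of $p$, an $m$-sparse system in $n$ variables over $\F_q((t))$ has at most $q^C$ isolated roots in $\F_q((t))^n$.
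\end{main}

Together with the results in characteristic zero (see \cite{PR}), this shows that $Y_L(n,k)$ is finite for every local field $L$. The theorem also gives degree-free bounds over every finitely generated field of characteristic $p$, since such a field has a valuation with finite residue field \cite[Section 4]{BM}.

The residue field is used only in the last step. The rest of the proof establishes the following statement, where the \emph{valuation vector} of $x$ is $(v(x_1),\dots,v(x_n))$.

\begin{main}[Special case of Theorem \ref{thm:tropical}]\label{main:2}
There is $N=N(p,n,m)$ such that, over any valued field of characteristic $p$, the isolated roots of an $m$-sparse system in $n$ variables have at most $N$ valuation vectors.
\end{main}

Simple examples limit what can be asked for. Multiplicities cannot be counted, because of $x^{p^j}-1$. The polynomials $x^{p^j}-x$ show that there is no root bound over $\overline{\F}_p((t))$, and by Fact \ref{fact:poonen} a power of $q$ is the right form for the bound. Theorem \ref{main:2} fails in mixed characteristic: over $\overline{\Q}_p$ the roots of $y^{p^j}=1$, $x=y-1$ have $j$ valuation vectors. Our proof uses compactness and gives no explicit value of $C$ or $N$. We do not know whether they can be chosen independently of $p$.

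The roots of a sparse system are the points where a linear space meets a subtorus. In an ultraproduct of counterexamples, the exponents defining the subtorus become non-standard integers. The difficulty special to characteristic $p$ is that $x+y=1$ implies $x^\sigma+y^\sigma=1$ for every power $\sigma$ of $p$, which spoils the usual dimension counts. We therefore treat a group $\Sigma$ of non-standard powers of $p$ as automorphisms, and measure dimension by difference transcendence degree. Our main technical result, Theorem \ref{thm:inequality}, is an inequality
\[
\td_\Sigma(L/B)\ \geq\ \rk(L/B)+\df(U).
\]
Here $\rk$ counts independent new values, and $\df(U)$ counts approximate multiplicative relations, with exponents outside $\Q(\Sigma)$, in a space $U$ of principal units.

This combines the valuation inequality of Wilkie \cite{Wil} and van den Dries \cite{vdD} in form with Ax's theorem \cite{Ax}. The closest earlier result is Kowalski's Ax--Schanuel inequality for $p$-adic powers of formal power series \cite[Proposition 2.2]{Kow26}, based on \cite{Kow19}. The case $H=p^\Z$ of our Proposition \ref{prop:orbital} is a valued version of it. Like Kowalski's proof, ours follows Ax in using logarithmic differentials, and passes to a saturated group of units.

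Several other ideas are borrowed. Deducing uniformity from a Schanuel inequality by compactness goes back to Zilber \cite{Zil}. Valued fields with one non-standard Frobenius were studied by Hrushovski \cite{Hru} and by Dor and Hrushovski \cite{DH}. Our spaces of differentials indexed by lattices are analogous to the Frobenius flocks of \cite{BDP}. The final count in a tree of balls is Poonen's \cite{Poo}. Bays and Martin \cite{BM} and Tartarotti \cite{Tar} use a finite residue field in the same way to turn statements about valued fields into incidence bounds.

\subsection{Overview}

Section \ref{sec:background} sets up the ultraproduct and collects basic facts on difference fields and valued vector spaces. Section \ref{sec:inequality} proves the valuation inequality. Each approximate relation holds up to some cut in the value group, and there are two kinds of cut. One is treated by a stabilizer argument in Section \ref{sec:nonorbital}, the other by differentials and a fixed point theorem in Section \ref{sec:orbital}. An induction combines them in Section \ref{sec:proof}. Section \ref{sec:applications} deduces Theorems \ref{main:1} and \ref{main:2} and a bound in terms of additive complexity. It uses only Section \ref{sec:background} and the statement of Theorem \ref{thm:inequality}.

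\section{Background}\label{sec:background}

\subsection{Notation and valued fields}

For valuation theory we refer to \cite{EP}. Fix a prime $p$. Let $K_i$, $i\in\mathbb N$, be algebraically closed, spherically complete, non-trivially valued fields of characteristic $p$. Every valued field of characteristic $p$ embeds in such a field. Choose a subfield $\Bbbk_i\subseteq K_i$ mapping isomorphically onto the residue field. Let $K$, $\Bbbk$, $\Gamma$ and $\sQ$ be the ultraproducts, along a non-principal ultrafilter, of the $K_i$, the $\Bbbk_i$, the value groups and $\Q$. An object is \emph{internal} if it is an ultraproduct of objects. We use \L o\'s's theorem freely, as well as \emph{saturation}: countably many internal sets with the finite intersection property have a common point.

The groups $\Gamma$, $K^\times/\Bbbk^\times$ and $\M:=\{u:v(u-1)>0\}$ are $\sQ$-vector spaces. Put $\M(F):=\M\cap F$. When doing linear algebra in $\M$ we write it additively, so that $\beta u$ means $u^\beta$. The \emph{level} of $u\in\M$ is $\ell(u):=v(u-1)$. For tuples, $v$ and $\ell$ denote the minimum over the entries. For $\beta\in\sQ$ let $[\beta]:=p^{\operatorname{ord}_p\beta}$, with $[0]=\infty$. Then
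\begin{equation}\label{eq:level}
\ell(u+u')\geq\min(\ell(u),\ell(u')),\qquad \ell(\beta u)=[\beta]\,\ell(u).
\end{equation}

Fix a countable group $\Sigma\subseteq p^{{}^*\Z}$ containing $P:=p^\Z$. Each $\sigma\in\Sigma$ acts on $K$ by the automorphism $a\mapsto a^\sigma$. For a group $P\subseteq H\subseteq\Sigma$, let $E_H$ be the subfield of $\sQ$ generated by $H$, and let $E:=E_\Sigma$. The map $[\,\cdot\,]$ is a valuation on $E_H$ with value group $H$ and residue field $\F_p$. Its valuation ring $O_H=\{[\beta]\geq1\}$ has maximal ideal $pO_H$. Representatives of $\Sigma/H$ form an $E_H$-basis of the ring $E_H[\Sigma]$, whose fraction field is $E$. If $H$ is convex and $\beta\in E$ has $[\beta]\in H$, then $[\beta-\beta']>H$ for some $\beta'\in E_H$: keep only the lowest coset in the numerator and the denominator.

For a convex subgroup $\Delta\subseteq\Gamma$ and a subfield $F\subseteq K$, let $F_\Delta$ be the residue field of $F$ for the valuation coarsened by $\Delta$. It is a valued field with value group $vF\cap\Delta$ and the same residue field as $F$. It is algebraically closed, or spherically complete, if $F$ is. We write $\bar a$ for residues in $K_\Delta$. If $H$ preserves $\Delta$, then $H$ acts on $K_\Delta$, and $E_H$ acts on $\Delta$ and on the principal units of $K_\Delta$. Note that $K_\Gamma=K$.

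An \emph{$F$-ball} is a set $\{x:v(x-c)\geq\gamma\}$ with $c\in F$ and $\gamma\in vF$.

\begin{fact}\label{fact:valued}
Let $F\subseteq F'$ be valued fields.
\begin{enumerate}
\item[(i)] \textup{(\cite[Theorem 3.4.3]{EP})} Suppose the residues of a tuple $x$ are algebraically independent over the residue field of $F$, and the values of a tuple $y$ are $\Q$-independent over $vF$. Then $(x,y)$ is algebraically independent over $F$, and the residues of $x$ generate the residue field extension of $F(x,y)/F$.
\item[(ii)] \textup{(Baur; see \cite[Proposition 12.1]{HHM})} Suppose $F$ is spherically complete and has the same residue field as $F'$. Then every finite-dimensional $F$-subspace of $F'$ has a basis whose values are distinct modulo $vF$.
\item[(iii)] \textup{(\cite{PC})} Suppose $F$ is spherically complete. A self-map $\psi$ of a ball in $F^n$ with $v(\psi(x)-\psi(y))>v(x-y)$ for $x\neq y$ has a fixed point.
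\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:fixed}
Let $\phi$ be a tuple of rational functions over $K$, defined at $(t,b)$. Let the convex subgroup $\Delta$ contain the values of the non-zero coefficients of $\phi$, of the non-zero entries of $(t,b)$, and of the denominators at $(t,b)$. Then there is $\gamma_0\in\Delta$ such that the following holds for all $\gamma>\gamma_0$. Let $D$ be the ball of radius $\gamma$ around a point $x$, and let $g$ be an internal map on $D$ with $v(g(y)-g(y'))\geq2v(y-y')$. If
\[
v(\phi(t,b)-x)\geq\gamma,\qquad v(g(x)-b)\geq2\gamma,\qquad v(t'-t)\geq2\gamma,
\]
then $y=\phi(t',g(y))$ has a solution in $D$, at which the denominators have the same values as at $(t,b)$.
\end{lemma}
\begin{proof}
Choose $\gamma_0\geq0$ in $\Delta$ so that, on the open ball of radius $\gamma_0$ around $(t,b)$, the denominators have constant value and $v(\phi(a)-\phi(a'))\geq v(a-a')-\gamma_0$. Then $y\mapsto\phi(t',g(y))$ is an internal strict contraction of $D$. Apply Fact \ref{fact:valued}(iii) in the fields $K_i$.
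\end{proof}

\subsection{Difference transcendence degree}

In this subsection we work in a field $K_\Delta$, with a group $P\subseteq G\subseteq\Sigma$ preserving $\Delta$ and a $G$-stable subfield $C$. In particular $C$ is perfect. Write $C\langle x\rangle_G$ for the $G$-stable field generated by $C$ and $x$. For a finite tuple $x$, put
\[
\td_G(x/C):=\td\big(x\,/\,C(x^\sigma:\sigma\in G,\ \sigma>P)\big).
\]
The next lemma identifies this with the usual difference transcendence degree \cite{Lev}, in analogy with Pinsker's formula for entropy.

The right-hand side is already attained when $\sigma$ ranges over some finite set $\Phi_0$. Let $H\supseteq P$ be convex in $G$ and let $\Phi\subseteq G/H$ be finite. We write $x^\Phi$ for the tuple of the $x^\sigma$, with one $\sigma$ from each coset in $\Phi$, and put $\partial\Phi:=\{\sigma\in\Phi:\sigma\Phi_0\not\subseteq\Phi\}$. Since $G/H$ is countable and abelian, it has a \emph{F\o lner sequence}: a sequence of finite sets along which $|\sigma\Phi\setminus\Phi|=o(|\Phi|)$ for each fixed $\sigma$.

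\begin{lemma}\label{lem:td}
\begin{enumerate}
\item[(i)] $\td_G(x,y/C)=\td_G(x/C)+\td_G(y/C\langle x\rangle_G)$.
\item[(ii)] $\td_H(x^\Phi/C)\leq\td_G(x/C)\,|\Phi|+|x|\,|\partial\Phi|$.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $H=P$. Expand $\td(x^\Phi/C)$ by the chain rule, starting with the largest $\sigma$. Each summand lies between $\td_G(x/C)$ and $|x|$, and equals the former if $\sigma\notin\partial\Phi$. So $\td(x^\Phi/C)/|\Phi|\to\td_G(x/C)$ along a F\o lner sequence. In the same way $\td(y^\Phi/C(x^\Phi))/|\Phi|\to\td_G(y/C\langle x\rangle_G)$, which proves (i). Now (i) is a chain rule for $\td_H$, and the same expansion gives (ii).
\end{proof}

Thus $\td_G$ is the rank function of a pregeometry $\cl_G$. A \emph{$G$-polynomial} is a finite sum $\sum c_\alpha Y^\alpha$ with distinct exponents $\alpha$, each a finite sum of elements of $G$; several variables are allowed in the same way. The field $\cl_G(C)$ consists of the zeros of non-zero $G$-polynomials over $C$. It contains $u^\beta$ for all principal units $u\in C$ and all $\beta\in E_G$. At a non-zero zero of a $G$-polynomial, two monomials have equal value. This and Fact \ref{fact:valued}(i) give, for $G$-stable $C'\supseteq C$,
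\begin{equation}\label{eq:abhyankar}
v\cl_G(C)=E_G\,vC,\qquad \dim_{E_G}\big(E_G\,vC'/E_G\,vC\big)\leq\td_G(C'/C).
\end{equation}

For a set $S$, let $C\{S\}:=C(a^\sigma:a\in S,\ \sigma\in G,\ \sigma\geq1)$. Let $\Omega_C(S)$ be the space of K\"ahler differentials of this field, with scalars extended to $K_\Delta$. Recall that in a field $F$ of characteristic $p$, the kernel of $\dd$ is $F^p$, and $F=F^p(t)$ whenever $\dd t$ spans the differentials. A \emph{lattice} in a finite-dimensional $E_G$-space is the $O_G$-span of a basis.

\begin{lemma}\label{lem:omega}
\begin{enumerate}
\item[(i)] For finite $x$, the space $\Omega_C(x)$ is spanned by $\dd x$ and has dimension $\td_G(x/C)$.
\item[(ii)] If $\Lambda$ is the $O_G$-span of a finite tuple $x$ of principal units, then $\Omega_C(x)\to\Omega_C(\Lambda)$ is bijective.
\item[(iii)] $\Omega_C(S)\to\Omega_{\cl_G(C)}(S)$ is bijective for every $S$.
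\end{enumerate}
\end{lemma}
\begin{proof}
The field $C\{x\}$ is generated by $x$ over the perfect field $C(x^\sigma:\sigma>P)$, which gives (i). Each $\beta\in O_G$ is $f/g$, where $f,g$ are integer combinations of elements $\sigma\geq1$ and $[g]=1$. Since $\dd(a^\sigma)=0$ for $\sigma>1$, the form $\dlog u^\beta$ is an $\F_p$-multiple of $\dlog u$ in $\Omega_C(u,u^\beta)$. So for finite $x\subseteq S\subseteq\Lambda$, the map $\Omega_C(x)\to\Omega_C(S)$ is a surjection between spaces of equal dimension. The same is true of the map in (iii) when $S$ is finite. Now pass to direct limits.
\end{proof}

\subsection{Closed fields}

We now work in $K$ and write $\cl:=\cl_\Sigma$.

\begin{definition}
A subfield $B\subseteq K$ is \emph{closed} if $\Bbbk\subseteq B=\cl(B)$ and $vB$ is countable. For closed fields $B\subseteq L$, put $\rk(L/B):=\dim_E(vL/vB)$.

For $f\in K$, let $D(f)$ be the intersection of the $B$-balls containing $f$. A tuple $(f_1,\dots,f_k)$ is \emph{free} over $B$ if every tuple in $D(f_1)\times\dots\times D(f_k)$ is $\cl$-independent over $B$.
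\end{definition}

The field $\Bbbk$ is closed. If $B$ is closed and $x$ is finite, then $\cl(B,x)$ is closed by \eqref{eq:abhyankar}. All closed fields have the same residue field as $K$.

The next lemma, a variant of Kaplansky's construction \cite{Kap}, completes $B$ without approximating elements of $L$ better than necessary.

\begin{lemma}\label{lem:completion}
Let $B\subseteq L$ be closed with $\td_\Sigma(L/B)<\infty$, and let $f_1,\dots,f_k\in L$ be free over $B$, where $k\geq0$. There is a spherically complete closed field $B^+\supseteq B$ with $vB^+=vB$ such that
\begin{enumerate}
\item[(i)] $L\cap B^+=B$, and every $L$-ball that meets $B^+$ meets $B$;
\item[(ii)] $\rk(\cl(B^+L)/B^+)\geq k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first describe one step. Let $D$ be the intersection of a chain of $B$-balls, with $D\cap B=\emptyset$. We may take the chain to be a strictly decreasing sequence, with centres $g_l\in B$ and radii $\gamma_l$. Use saturation to choose $g\in D$ as follows. If $D\cap L=\emptyset$, take any $g$. If there is $f\in D\cap L$, take $g$ with $v(g-f)$ smaller than every element of $vL$ that exceeds all $\gamma_l$. In both cases $g\notin L$, and in the second $v(g-f)\notin vL$.

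A non-zero $\Sigma$-polynomial $Q$ is an internal polynomial in some $Y^\sigma$, so it factors into linear terms. Suppose it has no zero in $D$. Its zero nearest to $g$ lies outside some ball of the chain. Then all its zeros do, and $vQ$ is constant on that ball. This applies to all $Q$ over $B$, so $v\cl(B,g)=vB$. In the first case it applies to all $Q$ over $L$.

In the second case, write $Q(f+Y)=\sum a_\alpha Y^\alpha$ for $Q$ over $L$. Then $vQ(f+Y)=\min_\alpha(va_\alpha+\alpha\,vY)$ unless $vY$ lies in a certain finite subset of $vL$. For large $l$, the values $v(g-f)$ and $v(g_l-f)$ lie in the same gap of any given finite subset of $vL$. So in both cases, for $Q,Q'$ over $L$, each of the conditions $Q(g)\neq0$ and $vQ(g)\leq vQ'(g)$ implies the same condition at $g_l$ for all large $l$.

Suppose the $L$-ball with centre $a$ and radius $\gamma$ meets $\cl(B,g)$. Then it contains a zero of some $Q(g,Y)\neq0$, with $Q(X,Y)$ over $B$. Write $Q(X,a+Y)=\sum Q_\alpha(X)Y^\alpha$. By the Newton polygon, a non-zero $Q(g,Y)$ has a zero in this ball exactly when $vQ_\alpha(g)+\alpha\gamma\leq vQ_0(g)$ for some $\alpha>0$. Hence $Q(g_l,Y)$ is non-zero and has a zero in the ball for large $l$. That zero lies in $B$. Also $L\cap\cl(B,g)=B$ by exchange, since $g\notin L$.

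Now replace $(B,L)$ by $(\cl(B,g),\cl(L,g))$ and iterate transfinitely, until the smaller field is spherically complete. The value group of the larger field stays countable by \eqref{eq:abhyankar}, and (i) follows by induction. In the first $k$ steps use $D(f_1),\dots,D(f_k)$. This is allowed, because by freeness $D(f_j)$ does not meet the field built in the first $j-1$ steps. Each of these steps enlarges the value group of the larger field, which gives (ii).
\end{proof}

\subsection{Valued vector spaces}\label{sec:spaces}

Consider $E$-spaces with a level function satisfying \eqref{eq:level}. Non-zero vectors $w_1,\dots,w_n$ are \emph{orthogonal} if $\ell(\sum\beta_iw_i)=\min[\beta_i]\ell(w_i)$ for all $\beta_i\in E$. This says that their leading terms are independent in the associated graded space. So all maximal orthogonal families in a finite-dimensional space $U$ have the same size $n(U)$, and the levels of $U$ lie in finitely many $\Sigma$-orbits.

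\begin{definition}
The \emph{defect} of $U$ is $\df(U):=\dim U-n(U)$.
\end{definition}

If a maximal orthogonal family of $X\subseteq U$ is extended to one of $U$, the added vectors are independent modulo $X$. Hence
\begin{equation}\label{eq:defect}
\df(X)\leq\df(U)\leq\df(X)+\dim(U/X).
\end{equation}
If $\df(U)=0$, then every subspace has an orthogonal complement, and so contains a best approximation to each vector of $U$. All of this also holds over the fields $E_H$.

A linear map $\pi$ is a \emph{contraction} if $\ell(\pi u)\geq\ell(u)$. We use Ingleton's Hahn--Banach theorem \cite{Ing}: a contraction from a subspace $X$ to a spherically complete space extends to the whole space. Indeed, to extend it to one more vector $u$, send $u$ to a common point of the chain of balls $\{y:\ell(y-\pi x)\geq\ell(u-x)\}$, $x\in X$.

Call a subspace of $\M$ \emph{new over $B$} if none of its non-zero vectors has level in $vB$. Let $\tilde E$ be a maximal immediate extension of the valued field $E$.

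\begin{lemma}\label{lem:HB}
\begin{enumerate}
\item[(i)] Let $B$ be closed and spherically complete, and let $U$ be new over $B$. There is a contracting projection $\M\to\M(B)$ that kills $U$. The kernel of any contracting projection onto $\M(B)$ is new over $B$.
\item[(ii)] A finite-dimensional $X$ has an isometric $E$-linear embedding $\iota$ into an $\tilde E$-space with an orthogonal basis of size $n(X)$. After enlarging the target, $\iota$ extends isometrically to any finite-dimensional $X'\supseteq X$. Orthogonal families remain orthogonal over $\tilde E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Extend the projection $\M(B)\oplus U\to\M(B)$. Suppose $u\neq0$ lies in the kernel and $\ell(u)\in vB$. Since the residue fields agree, some $b\in\M(B)$ has $\ell(u-b)>\ell(u)=\ell(b)$. This is impossible, as $u-b$ projects to $-b$.

(ii) Begin with the span of a maximal orthogonal family, and add one vector at a time. If the vector has a best approximation in the previous space, subtract it and add an orthogonal line to the target. This does not happen inside $X$. Otherwise the vector brings no new leading terms, so any contraction extending $\iota$ is an isometry. The last assertion holds because $\tilde E$ and $E$ have the same value group and residue field.
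\end{proof}

\section{The valuation inequality}\label{sec:inequality}

This section proves the following theorem.

\begin{theorem}\label{thm:inequality}
Let $B\subseteq L$ be closed fields with $\td_\Sigma(L/B)<\infty$. Let $U\subseteq\M(L)$ be a finite-dimensional $E$-subspace that is new over $B$. Then
\[
\td_\Sigma(L/B)\geq\rk(L/B)+\df(U).
\]
\end{theorem}

We will pass to an intermediate field $T$ that accounts for all the values of $L$. Some of the defect of $U$ survives over $T$ and is handled by induction. We show that the rest produces a tuple that is free over $T$.

\subsection{Extensions generated by values}\label{sec:tight}

Until the proof of Theorem \ref{thm:inequality}, fix a spherically complete closed field $B$ and a tuple $z$ of length $r$ whose values are $E$-independent modulo $vB$. Put $T:=\cl(B,z)$. For a field $F\supseteq B$, put $V(F):=\Q\,vF/vB$. Thus $V(T)=\bigoplus_iE\,v(z_i)$.

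\begin{lemma}\label{lem:disjoint}
Let $F,F'$ be subfields of some $K_\Delta$ containing $B_\Delta$, with $vF\cap vF'=vB_\Delta$. Then they are linearly disjoint over $B_\Delta$, and $v(FF')=vF+vF'$.
\end{lemma}
\begin{proof}
Take bases as in Fact \ref{fact:valued}(ii) for finite-dimensional subspaces of $F$ and $F'$. Their products have distinct values modulo $vB_\Delta$.
\end{proof}

\begin{lemma}\label{lem:tight}
Let $H\supseteq P$ be convex in $\Sigma$ and preserve $\Delta$. Every finite subset of $T_\Delta$ lies in $\cl_H(B_\Delta,\bar z')$ for a tuple $\bar z'$ in $T_\Delta$ whose values are $E_H$-independent modulo $vB_\Delta$.
\end{lemma}
\begin{proof}
Let $a$ consist of $z$ and lifts to $T$ of the given elements, and let $F:=B\langle a\rangle_H$. Put $\delta(F):=\td_H(F/B)-\dim E_HV(F)$. By \eqref{eq:abhyankar}, $\delta$ is non-negative and monotone on finitely generated $H$-stable extensions of $B$. We claim that $\delta(F)=0$.

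After multiplication by a common denominator, $E_HV(F)$ lies in the $E_H$-span of the $\sigma v(z_i)$ with $\sigma$ in a finite set $\Phi_1\subseteq\Sigma/H$. Any finite $\Phi\subseteq\Sigma/H$ has a subset $S$ with $|S|\geq|\Phi|/|\Phi_1|^2$ such that the sets $\sigma\Phi_1$, $\sigma\in S$, are disjoint. The spaces $\sigma E_HV(F)$, $\sigma\in S$, are then independent. By Lemmas \ref{lem:disjoint} and \ref{lem:td}(ii),
\[
|S|\,\delta(F)=\delta(B\langle a^S\rangle_H)\leq\delta(B\langle a^\Phi\rangle_H)\leq(r|\Phi|+|a||\partial\Phi|)-r|\Phi|.
\]
Letting $\Phi$ run through a F\o lner sequence proves the claim.

Choose $z'$ in $F$, with values in $\Delta$, giving a basis of the image of $E_HvF\cap\Delta$ in $E_HV(F)$. Extend it by $z''$ in $F$ to give a basis of $E_HV(F)$. The values of $z''$ are $E_H$-independent modulo $\Delta+vB$. If some $b\in F$ had residue outside $\cl_H(B_\Delta,\bar z')$, then $(b,z',z'')$ would be $\cl_H$-independent over $B$, by Fact \ref{fact:valued}(i) for the coarsened valuation. This contradicts $\delta(F)=0$.
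\end{proof}

The next lemma says that the values of a tuple in $T$ cannot be recovered from its distant translates.

\begin{lemma}\label{lem:local}
Let $H\supseteq P$ be convex in $\Sigma$, and let $a$ be a finite tuple in $T$. There is a finite $\Psi\subseteq\Sigma/H$ such that
\[
V(B(a))\cap V_\Psi=0,\qquad\text{where } V_\Psi:=E_HV\big(B(a^\sigma:\sigma H\notin\Psi)\big).
\]
\end{lemma}
\begin{proof}
We may assume that $a$ contains $z$. Suppose the lemma fails. As $V(B(a))$ has finite dimension over $\Q$, some $\gamma\neq0$ lies in every $V_\Psi$. Since $\sigma V_\Psi=V_{\sigma\Psi}$, the intersection of the $V_\Psi$ is an $E_H[\Sigma]$-module. So we may assume that $\gamma$ lies in the $E_H$-span of the $\sigma v(z_i)$ with $\sigma$ in a finite set $\Phi_1\subseteq\Sigma/H$.

Let $\Phi_0$ be the set used to define $\partial$ for the tuple $a$. Choose $S$ far along a F\o lner sequence of $\Sigma/H$, so that $\sigma\Phi_1\subseteq S$ for at least half of the $\sigma\in S$, and $|a|\,|S\Phi_0^{-1}\setminus S|\leq|S|/4$. There is a finite set $A$, disjoint from $S$, with $\sigma\gamma\in E_HV(B\langle a^A\rangle_H)$ for all $\sigma\in S$.

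A set $\Phi$ much further along the sequence contains $N\geq c|\Phi|$ disjoint translates of $A\cup S$, where $c>0$ does not depend on $\Phi$. Remove the corresponding $N$ translates of $S$ to obtain $\Phi'$. The space $E_HV(B\langle a^{\Phi'}\rangle_H)$ contains $\sigma v(z_i)$ for $\sigma\in\Phi'$. It also contains at least $N|S|/2$ independent elements $\sigma\gamma$ supported on the removed set. By \eqref{eq:abhyankar} and Lemma \ref{lem:td}(ii),
\[
r|\Phi'|+\tfrac12N|S|\leq r|\Phi'|+|a||\partial\Phi'|\leq r|\Phi'|+|a||\partial\Phi|+\tfrac14N|S|.
\]
This is impossible, since $|\partial\Phi|=o(|\Phi|)$.
\end{proof}

\begin{definition}
A \emph{cut} is a non-empty initial segment $\cut$ of $(vT)_{>0}$ with no largest element. Cuts are ordered by inclusion, and $\Sigma$ acts on them. The stabilizer $H$ of $\cut$ is a convex subgroup of $\Sigma$, possibly trivial. The cut is \emph{orbital} if some $H$-orbit is cofinal in it.

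An element $u\in\M$ is a \emph{$\cut$-limit} of $X\subseteq\M$ if for every $\gamma\in\cut$ some $x\in X$ has $\ell(u-x)\geq\gamma$. It is a \emph{proper} $\cut$-limit if moreover no $x\in X$ has $\ell(u-x)>\cut$.
\end{definition}

\begin{remark}\label{rem:p}
We have $p\in H$ if $\cut$ is orbital, since $H$ is then non-trivial. The same holds if a finite-dimensional subspace of $\M(T)$ has a proper $\cut$-limit. In that case $\cut$ has an increasing cofinal sequence in a single $\Sigma$-orbit, and each term is at least $p$ times the previous one. When $p\in H$, the cut is cofinal in the convex subgroup $\Delta$ of $\Gamma$ that it generates.
\end{remark}

In the next two subsections, $\cut$ is a cut with $p\in H$, and $\Delta$ is this subgroup.

\subsection{Non-orbital cuts}\label{sec:nonorbital}

\begin{prop}\label{prop:nonorbital}
Suppose $\cut$ is not orbital. Let $X\subseteq\M(T)$ be new over $B$, with an orthogonal basis $w_1,\dots,w_n$. Let $\tau\in\M^k$ be such that every non-trivial $\Q$-combination of its entries is a proper $\cut$-limit of $X$. Then the residues of $\tau$ in $K_\Delta$ are algebraically independent over $T_\Delta$.
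\end{prop}
\begin{proof}
Let $a$ be any finite tuple in $T$ containing $z$ and $w$, and let $F$ be the algebraic closure of $B(a)$. It suffices to prove independence over $F_\Delta$. Rescale the $w_j$ by elements of $\Sigma$ so that $\sigma\ell(w_j)$ and $\ell(w_{j'})$ can be archimedean equivalent only when $\sigma\in P$.

Given $\tau'\in X^k$, let $\lambda$ be the convex subgroup generated by $\ell(\tau-\tau')$. Since $\cut$ is not orbital, some $\tau''\in X^k$ has $\ell(\tau-\tau'')>\lambda$. Write $\tau''-\tau'=bw$ for a matrix $b$ over $E$. By our normalization, the entries with $[b_{ij}]\ell(w_j)\in\lambda$ all have $[b_{ij}]$ in a single coset $\sigma P$. Therefore
\begin{equation}\label{eq:theta}
\ell(\tau-\tau'-\theta)>\lambda,\qquad\text{where }\theta=\sigma Aw
\end{equation}
for a non-zero rational matrix $A$. Call $\tau'$ \emph{good} if $\sigma V(B(w))\cap V(F(\tau'))=0$.

\medskip
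\underline{Claim:} There are good $\tau'$ with $\ell(\tau-\tau')$ arbitrarily large in $\cut$.

\begin{proof}[Proof of Claim]
Consider groups $H\subseteq G\subseteq\Sigma$ with $G/H$ finitely generated.

\underline{Case 1:} There is no such $G$ for which all $\tau_i$ are $\cut$-limits of $E_Gw$.

Take $G$ so large that $a$ lies in $\cl_G(B,z)$ and $(E_Gw)^k$ approximates $\tau$ to the required level. There is $\gamma\in\cut$ with $\ell(\tau-\tau')<\gamma$ for all $\tau'\in(E_Gw)^k$. Choose a matrix $c$ over $E$ with $\ell(\tau-cw)>P\gamma$.

Each $\beta\in E$ has a best approximation $\beta'\in E_G$. To see this, write $\beta=f/g$ with $f,g\in E_G[\Sigma]$. This ring has an orthogonal basis over $E_G$, so $f$ has a best approximation in $E_Gg$. Moreover $[\beta-\beta']\notin G$, since otherwise $\beta'$ could be improved.

Let $c'$ be the matrix of best approximations to the entries of $c$, and put $\tau':=c'w$. This is a best approximation to $\tau$ in $(E_Gw)^k$, and the corresponding $\sigma$ is not in $G$. Both $V(B(w))$ and $V(F(\tau'))$ lie in $\bigoplus E_Gv(z_i)$, and $\sigma E_G\cap E_G=0$. So $\tau'$ is good.

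\underline{Case 2:} All $\tau_i$ are $\cut$-limits of $E_Gw$ for some such $G$.

Then $G\neq H$, as $\cut$ is not orbital. Choose $g>H$ in the smallest non-trivial convex subgroup of $G/H$. Since $g\cut\neq\cut$, there is $\gamma\in\cut$ with $g\gamma>\cut$. Fix $\tau^0\in(E_Gw)^k$ with $\ell(\tau-\tau^0)\geq\gamma$. Better approximations over $E_G$ have the form $\tau^0+cw$ with $[c_{ij}]\ell(w_j)\geq\gamma$. Write $c_{ij}=f/(1-\epsilon)$ with $f,\epsilon\in E_H[G]$ and $[\epsilon]>H$. Some power of $[\epsilon]$ exceeds $g$, so truncating the geometric series causes an error of level above $\cut$. Thus $\tau-\tau^0$ is approximated, to every level in $\cut$, by finite sums
\[
\sum\sigma A_{\sigma,j}w_j,\qquad A_{\sigma,j}\in E_H^k,
\]
where $\sigma$ runs over fixed representatives of $G/H$.

If $\sigma\ell(w_j)\in\cut$, then its $H$-orbit is bounded in $\cut$, so $A_{\sigma,j}$ is the same in all sufficiently close approximations. Call $(\sigma,j)$ a \emph{term} if this eventual coefficient is non-zero. There are infinitely many terms, but only finitely many with level below a given element of $\cut$. List them in order of level.

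Apply Lemma \ref{lem:local} to $(a,\tau^0)$, and enlarge $\Psi$ so that $1\in\Psi=\Psi^{-1}$. Join two terms $(\sigma,j)$ and $(\sigma',j')$ by an edge if $\sigma'/\sigma\in\Psi$. This graph is locally finite. For fixed $\eta>H$, only finitely many pairs of terms with the same $j$ have ratio $\eta$ modulo $H$, because $\eta\cut\neq\cut$. If a component has more than $n$ terms, then within distance $n$ of each of its terms there are two with the same $j$, and their ratio lies in $\Psi^{2n}$. Hence all but finitely many terms lie in components of size at most $n$.

Let $(\sigma,j)$ be the first term of such a component, as late in the list as we like, with $\sigma\notin\Psi$. Let $\tau'$ be $\tau^0$ plus the contributions of all earlier terms. The element attached to $\tau'$ in \eqref{eq:theta} lies in $\sigma H$. The field $F(\tau')$ lies in the $\cl_H$-closure over $B$ of the translates of $(a,\tau^0)$ by cosets outside $\sigma\Psi$. So $\tau'$ is good by Lemma \ref{lem:local}.
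\end{proof}

Let $\lambda$ range over convex subgroups generated by single elements of $\cut$. If $\lambda\subseteq\lambda'\subseteq\Delta$, then an algebraic relation for $\bar\tau$ over $F_{\lambda'}$ reduces to one over $F_\lambda$, after division by a coefficient of least value. So it suffices to prove that $\bar\tau$ is independent over $F_\lambda$ for large $\lambda$. We use induction on $k$, the case $k=0$ being trivial.

Suppose $\bar\tau$ is dependent over every $F_\lambda$. By induction, for large $\lambda$ its locus $Z_\lambda\subseteq\mathbb G_m^k$ over $F_\lambda$ is a hypersurface, with an irreducible equation $Q_\lambda$. Let $S_\lambda\subseteq\Q^k$ be spanned by the differences of the exponents of $Q_\lambda$. For $\lambda\subseteq\lambda'$, the polynomial $Q_\lambda$ divides the reduction of $Q_{\lambda'}$, so $S_\lambda\subseteq S_{\lambda'}$. Hence $S_\lambda$ is eventually a fixed space $S$. If $S\neq\Q^k$, then a basis of $S\cap\Z^k$ gives a shorter tuple of monomials in $\tau$ that is dependent for all $\lambda$, contrary to the induction hypothesis. So $S=\Q^k$, and $Z_\lambda$ has finite stabilizer in $\mathbb G_m^k$ for large $\lambda$.

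The spaces $V(B(w))$ and $V(F(\tau))$ are finite-dimensional $\Q$-subspaces of an $E$-space. Choosing coordinates and clearing denominators shows that
\begin{equation}\label{eq:far}
\sigma V(B(w))\cap V(F(\tau))=0
\end{equation}
for all but finitely many $\sigma$ modulo $P$. By the claim, there is a good $\tau'$ for which \eqref{eq:far} holds and $Z_\lambda$ has finite stabilizer.

We finish with the usual stabilizer argument for pairwise independent elements (compare \cite{Zie}). By \eqref{eq:theta}, $\bar\tau=\bar\tau'\bar\theta$ in $\mathbb G_m^k(K_\lambda)$. The locus $\Theta$ of $\bar\theta$ over $B_\lambda$ is infinite, since $\ell(\theta)\in\lambda\setminus vB$. By Lemma \ref{lem:disjoint}, $\bar\theta$ is generic in $\Theta$ over $F_\lambda(\bar\tau')$, and also over $F_\lambda(\bar\tau)$. The first fact gives $\bar\tau\bar\theta^{-1}\Theta\subseteq Z_\lambda$. The second then gives $Z_\lambda\Theta^{-1}\Theta\subseteq Z_\lambda$. So the stabilizer is infinite, a contradiction.
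\end{proof}

\subsection{Orbital cuts}\label{sec:orbital}

Suppose now that $\cut$ is orbital. We work in $K_\Delta$, and lattices and the spaces $\Omega_C$ refer to the group $H$. Call a principal unit $u$ \emph{deep} if $\ell(u)\in\Delta$ and $H\ell(u)$ is cofinal in $\Delta$. The deep units of $K_\Delta$, together with $1$, form an $E_H$-space. Let $U$ be a finite-dimensional subspace with $U\cap B_\Delta=\{1\}$.

Let $\hat E_H$ be the Cauchy completion of $E_H$, and let $\hat U:=\hat E_H\otimes U$. Since the units are deep, a sequence in $U$ tending to $0$ in $\hat U$ has levels tending to infinity in $\Delta$. Let $M(U)\subseteq\hat U$ be the set of limits of convergent sequences in $U$ whose levels tend to infinity. This is an $\hat E_H$-subspace, and $M(U_1)=M(U)\cap\hat U_1$ for subspaces $U_1\subseteq U$. When $H=P$, it is the space of $p$-adic multiplicative relations. Put
\[
r(U):=\dim_{E_H}\big(E_H\,vB_\Delta(U)/vB_\Delta\big).
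\]

\begin{prop}\label{prop:orbital}
$\td_H(U/B_\Delta)\geq\dim M(U)+r(U)$.
\end{prop}

We need two lemmas. For a lattice $\Lambda\subseteq U$ with closure $\hat\Lambda\subseteq\hat U$, put
\[
N(\Lambda):=U\cap(\hat\Lambda+M(U)).
\]
Elements of $N(\Lambda)$ are approximated by elements of $\Lambda$ to arbitrarily high level. Moreover $N(\Lambda)=\Lambda+pN(\Lambda)$, so $\Omega_C(\Lambda)\to\Omega_C(N(\Lambda))$ is onto for every $C$.

\begin{lemma}\label{lem:hensel}
$\dim\Omega_{B_\Delta}(N(\Lambda))\geq r(U)$ for every lattice $\Lambda\subseteq U$.
\end{lemma}
\begin{proof}
Let $x$ be a basis of $\Lambda$, and let $t$ be a subtuple such that $\dd t$ is a basis of $\Omega_{B_\Delta}(N(\Lambda))$. Then $x=\phi(t,u^p)$ for rational functions $\phi$ over $B_\Delta$ and a finite tuple $u$ in $N(\Lambda)$. Lift these data to $K$.

Let $\gamma\in\Delta$ be large, and choose a matrix $\beta$ over $O_H$ with $v(x^\beta-u)\geq\gamma$. Apply Lemma \ref{lem:fixed} with $g(y)=y^{p\beta}$ and $t'=t$, and reduce to $K_\Delta$. We obtain $y$ with $v(y-x)\geq\gamma$ and $y=\phi(t,(y^\beta)^p)$. The space $\Omega_{B_\Delta}(t,y,y^\beta)$ is spanned by $\dd t$, so $\td_H(y/B_\Delta)\leq|t|$.

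Choose $r(U)$ elements of $B_\Delta(U)$ whose values are $E_H$-independent modulo $vB_\Delta$. They are fixed rational functions of finitely many monomials in $x$ with exponents in $E_H$. For large $\gamma$, replacing $x$ by $y$ does not change their values. So $r(U)\leq|t|$ by \eqref{eq:abhyankar}.
\end{proof}

\begin{lemma}\label{lem:saturation}
Let $C=\cl_H(C)$ satisfy $U\cap C=\{1\}$. Every lattice $\Lambda\subseteq U$ lies in a lattice $\Lambda'$ such that $\Omega_C(\Lambda)\to\Omega_C(\Lambda')$ is bijective and $\dlog:\Lambda'/p\Lambda'\to\Omega_C(\Lambda')$ is injective.
\end{lemma}
\begin{proof}
Let $x$ be a basis of $\Lambda$, of length $m\geq1$, and let $t$ be a subtuple such that $\dd t$ is a basis of $\Omega_C(\Lambda)$. By Lemma \ref{lem:omega}, $\td_H(t/C)=\td_H(x/C)=|t|$. Let $\R$ be the set of $a\in\cl_H(C,t)$ such that $\dd t$ spans $\Omega_C(t,a)$. Since this space has dimension $|t|$, it is equivalent to ask that $\dd t$ be independent in it.

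For finite $S\subseteq\R$, the forms $\dd t$ span $\Omega_C(t,S)$. They are therefore independent there, and so $C\{t,S\}\subseteq\R$. It follows that $\R$ is a field whose differentials have basis $\dd t$, and that the fields $\R^\sigma$ decrease as $\sigma\in H$ increases. The field $\R$ is separably closed, is closed under $O_H$-powers of principal units, and contains $\Lambda$. The field $\R_\infty:=\bigcap_{j\in\mathbb N}\R^{p^j}$ is algebraically closed, and $t$ is algebraically independent over it.

\medskip
\underline{Step 1:} For each $a\in\cl_H(C,t)\setminus C$ there is $\nu(a)\in H$ with $a\in\R^{\nu(a)}\setminus\R^{p\nu(a)}$.

Take a minimal algebraically dependent set over $C$ among the $t_i^\sigma$ and $a^\sigma$, $\sigma\in H/P$. It involves both $t$ and $a$. Translate it so that the least $\sigma$ occurring with $t$ is $1$. Then replace $a$ by a translate so that the same holds for $a$. Let $F:=C(t^\sigma,a^\sigma:\sigma>P)$, a perfect field with $\td(t,a/F)=|t|$. The element $a$ is algebraic over $F(t)$, so $t$ is independent over $F$. Some $t_i$ is algebraic over $F(a,t_j:j\neq i)$, so $a$ is transcendental over $F$. Hence there is a least $j\in\Z$ for which $a^{p^j}$ is separable over $F(t)$. This element lies in $\R$ and has non-zero differential, so it is not in $\R^p$.

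\medskip
\underline{Step 2:} $U\cap\R$ contains $m$ elements that are multiplicatively independent modulo $\R_\infty$.

Let $m'$ be the largest number of such elements. Filter $U$ by the class of $\nu$ in $H/P$. The graded pieces are translates of each other, and have dimension $m'$ over $\Q$. For finite $\Phi\subseteq H/P$, the $\Q$-span of $x^\Phi$ has dimension $m|\Phi|$. So $\nu$ takes at least $m|\Phi|/m'$ values modulo $P$ on it.

Take one element for each of these values outside $\Phi$, together with $t^\Phi$. Listed by decreasing $\nu$, the elements of class $\sigma$ are algebraically independent over $\R_\infty^\sigma$, which contains all elements of larger class. Hence
\[
\td(x^\Phi/C)\geq|t||\Phi|+(m/m'-1)|\Phi|.
\]
Along a F\o lner sequence, Lemma \ref{lem:td}(ii) now gives $m'\geq m$.

\medskip
\underline{Step 3:} Let $x'$ be these $m$ elements, and put $F':=\R_\infty(t,x')$. This field contains $C\{t,x'\}$, so $\dd t$ is a basis of its differentials. Hence they inject into those of $\R$. Since $F'$ is finitely generated over an algebraically closed field, $F'^\times/\R_\infty^\times$ is free abelian: it embeds in the divisors of a normal projective model. So the elements of the $\Q$-span of $x'$ that lie in $F'$ form a free abelian group of rank $m$. Let $x''$ be a basis.

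A monomial in $x''$ is a $p$-th power in $F'$ only if all its exponents are divisible by $p$. So the forms $\dlog x''_i$ are $\F_p$-independent in the differentials of $\R$. Therefore $\nu(\sum\beta_ix_i'')=\min[\beta_i]$ for $\beta_i\in E_H$ not all zero. It follows that $\Lambda':=U\cap\R$ is the lattice with basis $x''$, and it has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:orbital}]
We use induction on $\dim U$, and may assume that $U$ is non-trivial. Then $r(U)\geq1$ by Fact \ref{fact:valued}(ii). Among the fields $C=\cl_H(C)$ between $B_\Delta$ and $\cl_H(B_\Delta,U)$, choose a maximal one satisfying
\begin{equation}\label{eq:C}
\dim\Omega_C(N(\Lambda))\geq r(U)\quad\text{for all lattices }\Lambda\subseteq U.
\end{equation}
Such fields exist by Lemmas \ref{lem:hensel} and \ref{lem:omega}(iii). For any lattice $\Lambda$ we have
\begin{equation}\label{eq:constants}
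\bigcap_{s\in H}C(N(s\Lambda))=C.
\end{equation}
Indeed, the left-hand side is an $H$-stable field contained in $C(N(\Lambda'))$ for every lattice $\Lambda'$. So it satisfies \eqref{eq:C}, as does its closure by Lemma \ref{lem:omega}(iii).

Let $U_1:=U\cap C$. By \eqref{eq:C}, $U_1\neq U$, so $\td_H(C/B_\Delta)\geq\dim M(U_1)$ by induction. Write $U=U_1\oplus U'$, and let $M'$ be the projection of $M(U)$ to $\hat U'$. Its dimension is $e:=\dim M(U)-\dim M(U_1)$. It remains to prove
\begin{equation}\label{eq:goal}
\td_H(U'/C)\geq e+r(U).
\end{equation}
For a lattice $\Lambda\subseteq U'$, put $N'(\Lambda):=U'\cap(\hat\Lambda+M')$. As $U_1$ is dense in $\hat U_1$, this is the projection of $N(\Lambda_1\oplus\Lambda)$ for any lattice $\Lambda_1\subseteq U_1$. So \eqref{eq:C} and \eqref{eq:constants} hold for $N'$ too.

The map $\dlog$ extends to $\hat\Lambda$, because $\hat\Lambda/p\hat\Lambda=\Lambda/p\Lambda$. Choose $\Lambda\subseteq U'$ so that the span of $\dlog(M'\cap\hat\Lambda)$ in $\Omega_C(\Lambda)$ has the largest possible dimension. By Lemma \ref{lem:saturation} applied to $U'$, we may also assume that $\dlog$ is injective on $\Lambda/p\Lambda$. The module $M'\cap\hat\Lambda$ is a direct summand of $\hat\Lambda$. Let $\mu_1,\dots,\mu_e$ be a basis of it, and let $R\subseteq K_\Delta^e$ be the space of linear relations among the $\dlog\mu_j$. We show that $R=0$.

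For $s\geq1$ in $H$, consider the lattice
\[
\Lambda_s:=U'\cap\big((M'\cap\hat\Lambda)+s\hat\Lambda\big)\subseteq\Lambda\cap N'(s\Lambda).
\]
The $\mu_j$ are also a basis of $M'\cap\hat\Lambda_s$. Every relation among the $\dlog\mu_j$ in $\Omega_C(\Lambda_s)$ remains valid in $\Omega_C(\Lambda)$. By the choice of $\Lambda$, the two spaces of relations are equal. So $R$ is defined over $C(\Lambda_s)$ for every $s$. By \eqref{eq:constants}, its reduced echelon basis has entries in $C$.

The Cartier operator on closed forms of the field $C(\Lambda)$ is additive and sends $c\dlog h$ to $c^{1/p}\dlog h$ for $c\in C$ \cite[Section 9.2]{GS}. So $R$ is stable under taking $p$-th roots of coordinates, and its echelon basis is defined over $\F_p$. Since $\dlog$ is injective on $\Lambda/p\Lambda$, we get $R=0$.

Finally, the surjection $\Omega_C(\Lambda)\to\Omega_C(N'(\Lambda))$ kills each $\dlog\mu_j$, since an element of $\Lambda$ congruent to $\mu_j$ modulo $p\hat\Lambda$ lies in $pN'(\Lambda)$. Together with \eqref{eq:C} and Lemma \ref{lem:omega}, this proves \eqref{eq:goal}.
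\end{proof}

\begin{corollary}\label{cor:orbital}
Let $(w,y)$ be a finite tuple in $\M$ such that every non-trivial $E_H$-combination of its entries is deep, with level outside $vB$. Suppose $w$ is orthogonal and each $y_j$ is a $\cut$-limit of $E_Hw$. Then $\td_H(\bar w,\bar y/T_\Delta)\geq|y|$.
\end{corollary}
\begin{proof}
Let $Y$ be the $E_H$-span of $(\bar w,\bar y)$, which we may assume non-trivial. The coefficients of the approximations to $y_j$ form Cauchy sequences, as $w$ is orthogonal. So $\dim M(Y)\geq|y|$.

By Lemma \ref{lem:tight}, $\td_H(Y/T_\Delta)=\td_H(Y/B_\Delta\langle\bar z'\rangle_H)$ for a tuple $\bar z'$ in $T_\Delta$ with $E_H$-independent values modulo $vB_\Delta$. Choose $u\neq1$ in $Y$ of such high level that the field elements $1+(u-1)\bar z_i'$ are deep. In the space spanned by these and $Y$, let $U\supseteq Y$ be a complement to the subspace of elements of $B_\Delta$. Then $r(U)\geq|\bar z'|$, and Proposition \ref{prop:orbital} gives
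\[
|\bar z'|+\td_H(Y/T_\Delta)=\td_H(U/B_\Delta)\geq|y|+|\bar z'|.\qedhere
\]
\end{proof}

\subsection{Proof of the inequality}\label{sec:proof}

Keep $B$ and $T$ as in Section \ref{sec:tight}. Let $W$ be the kernel of a contracting projection $\pi:\M\to\M(B)$, and put $W_T:=W\cap T$.

\begin{lemma}\label{lem:nodefect}
Every finite-dimensional subspace of $W_T$ has defect zero.
\end{lemma}
\begin{proof}
Otherwise take a maximal orthogonal family $w$ in the subspace, and a vector $y$ of the subspace outside its span. Then $y$ has no best approximation in $Ew$, so it is a proper $\cut$-limit of $Ew$ for some cut $\cut$. If $\cut$ is not orbital, Proposition \ref{prop:nonorbital} contradicts $y\in T$.

If $\cut$ is orbital, subtract an approximation to make $y$ deep. Keep only those $w_j$ that have a deep multiple, and rescale them to be deep. Then $y$ is a $\cut$-limit of their $E_H$-span, and Corollary \ref{cor:orbital} contradicts $y\in T$.
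\end{proof}

Let $L\supseteq T$ be closed with $vL=vT$. For $u\in W\cap L$ outside $T$, put
\[
\cut(u):=\{\gamma\in(vT)_{>0}:\ \ell(u-u')\geq\gamma\text{ for some }u'\in\M(T)\}.
\]
This is a cut, because $L/T$ is immediate. Applying $1-\pi$ shows that $u'$ can always be taken in $W_T$. Call $u_1,\dots,u_s\in W\cap L$ \emph{cut-orthogonal} if every non-trivial $E$-combination $\sum\beta_iu_i$ lies outside $T$ and has cut $\min_{\beta_i\neq0}[\beta_i]\cut(u_i)$.

\begin{prop}\label{prop:free}
Let $X_0\subseteq W_T$ be finite-dimensional, let $u_1,\dots,u_s$ be cut-orthogonal, and put $X:=X_0+\sum Eu_i$. Then $L$ contains a tuple of length $\df(X)$ that is free over $T$.
\end{prop}
\begin{proof}
Rescale the $u_i$ so that their cuts $\cut_i$ are pairwise equal or in different $\Sigma$-orbits.

\medskip
\underline{Step 1:} We sort the defect according to cuts.

Take $\iota$ as in Lemma \ref{lem:HB}(ii). The induced map on $\tilde E\otimes X$ has a kernel of dimension $\df(X)$. By Lemma \ref{lem:nodefect}, this kernel meets $\tilde E\otimes X_0$ trivially. Project it to the coordinates of the $u_i$ and row reduce, always pivoting at an entry $\beta_i$ of the current row for which $[\beta_i]\cut_i$ is least. This gives a set $J$ of $\df(X)$ indices and relations
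\[
\iota u_j+\sum_{i\notin J}\beta_{ji}\,\iota u_i\in\tilde E\,\iota X_0\quad(j\in J),
\]
where $[\beta_{ji}]\cut_i\supseteq\cut_j$ whenever $\beta_{ji}\neq0$.

From now on we freely enlarge $X_0$ inside $W_T$ and extend $\iota$. Fix a cut $\cut$ among the $\cut_j$, $j\in J$, with stabilizer $H$. Put $I_\cut:=\{i:\cut_i=\cut\}$ and $J_\cut:=J\cap I_\cut$. If $[\beta]\cut_i\supsetneq\cut$, then $\beta\iota u_i$ lies in $\tilde E\iota X_0$ up to an error of level above $\cut$, once $X_0$ contains a close enough approximation to $u_i$. Dropping such summands, we obtain for $j\in J_\cut$
\begin{equation}\label{eq:relation}
\iota u_j+\sum_{i\in I_\cut\setminus J}\beta_{ji}\,\iota u_i\in\tilde E\,\iota X_0+\{\text{level}>\cut\},
\end{equation}
where each $\beta_{ji}$ is zero or has $[\beta_{ji}]\in H$.

\medskip
\underline{Step 2:} We show that $p\in H$, and find $|J_\cut|$ elements of $W\cap L$ with cut $\cut$ whose residues are $\cl_H$-independent over $T_\Delta$. Here $\Delta$ is generated by $\cut$.

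\underline{Case 1:} $\cut$ is not orbital.

Coarsen the valuations of $E$ and $\tilde E$ by $H$. Choose coarse units $\omega_0=1,\omega_1,\dots,\omega_b\in\tilde E$ whose residues are linearly independent over the coarse residue field of $E$, and span a space containing the residues of the $\beta_{ji}$. Write $\beta_{ji}=\sum_l\beta_{ji}^{(l)}\omega_l+\epsilon_{ji}$, with $\beta_{ji}^{(l)}\in E$ coarsely integral and $[\epsilon_{ji}]>H$. The $\epsilon_{ji}$ can be dropped as in Step 1. The left-hand side of \eqref{eq:relation} becomes $\sum_l\omega_l\,\iota\tau_j^{(l)}$, where each $\tau_j^{(l)}$ is a $\cut$-limit of $W_T$ and
\[
\tau_j^{(0)}=u_j+\sum_{i\in I_\cut\setminus J}\beta_{ji}^{(0)}u_i.
\]

Now fix $X_0$. We claim that $\tau_j^{(0)}$ is a $\cut$-limit of $X_0$. Given $\gamma\in\cut$, approximate each $\tau_j^{(l)}$ by some $a_l\in W_T$ to a level above $H\gamma$. By Lemma \ref{lem:nodefect}, $X_0$ has an orthogonal complement in $X_0+\sum Ea_l$. Let $a_l'$ be the component of $a_l$ in it. Then $\sum\omega_l\iota a_l'$ has level above $H\gamma$. For $\alpha_l\in E$ not all zero, we have $[\sum\omega_l\alpha_l]\in H\cdot\min[\alpha_l]$. Reading off coordinates in an orthogonal basis gives $\ell(a_0')>H\gamma$, which proves the claim.

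By cut-orthogonality, every non-trivial combination of the $\tau_j^{(0)}$ whose non-zero coefficients have value in $H$ has cut $\cut$. So it is a proper $\cut$-limit of $X_0$, and $p\in H$ by Remark \ref{rem:p}. Now apply Proposition \ref{prop:nonorbital} to finite subfamilies of the $\sigma\tau_j^{(0)}$, $\sigma\in H/P$. It shows that the $\tau_j^{(0)}$ are as required.

\underline{Case 2:} $\cut$ is orbital.

Subtract elements of $W_T$ to make the $u_i$, $i\in I_\cut$, deep. From an orthogonal basis of $X_0$, keep the vectors that have a deep multiple, and rescale them to be deep. The others contribute only errors of level above $\cut$ to \eqref{eq:relation}. Let $Y$ be the $E_H$-span of the vectors kept and the $u_i$, $i\in I_\cut$. Every non-trivial combination of these generators is deep, by orthogonality and cut-orthogonality.

Let $w$ be a maximal $E_H$-orthogonal family in $Y$. It is also $E$-orthogonal, because two deep levels in the same $\Sigma$-orbit are in the same $H$-orbit. By \eqref{eq:relation}, up to errors of level above $\cut$, the set $\iota Y$ lies in an $\tilde E$-space of dimension at most $\dim Y-|J_\cut|$. Hence $|w|\leq\dim Y-|J_\cut|$.

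We claim that each non-zero $y\in Y$ is a $\cut$-limit of $E_Hw$. Let $\gamma\in\cut$ exceed the levels of $y$ and the $w_i$. Choose $h\leq1$ in $H$ with $h\ell(w_i)\leq\ell(y)$ for all $i$. Approximate $y,w$ by $y',w'$ in $W_T$ to a level above $\gamma/h$. By Lemma \ref{lem:nodefect}, $y'$ has a best approximation $\sum b_iw_i'$ with $b_i\in E$, and necessarily $[b_i]\geq h$. Choose $b_i'\in E_H$ with $[b_i-b_i']>H$. Then $y-\sum b_i'w_i$ and $y'-\sum b_iw_i'$ agree to a level above $\gamma$. If the former had level at most $\gamma$, we could add it to the orthogonal family $w$. This proves the claim.

Corollary \ref{cor:orbital} now shows that the residues of $Y$ have $\td_H$ at least $|J_\cut|$ over $T_\Delta$. As $X_0\subseteq T$, some $|J_\cut|$ of the $u_i$ are as required.

\medskip
\underline{Step 3:} The elements found in Step 2, for all $\cut$ together, form a free tuple $f$.

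Let $f_i'\in D(f_i)$, so that $v(f_i'-f_i)>\cut(f_i)$. Take finitely many translates $(f_i')^\sigma$, $\sigma\in\Sigma/P$, and group them by the cut $\sigma\cut(f_i)$. Let $\Delta_1\supsetneq\Delta_2\supsetneq\cdots$ be the corresponding convex subgroups. By Step 2, the residues of the $l$-th group are algebraically independent over $T_{\Delta_l}$. They lie in the topological closure of $T_{\Delta_l}$.

Adjoin the groups to $T$ in this order. Suppose that before the $l$-th step the residue field at $\Delta_l$ is $T_{\Delta_l}$. By Fact \ref{fact:valued}(i), the $l$-th group is algebraically independent over the field built so far, and the new residue field at $\Delta_l$ lies in the closure of $T_{\Delta_l}$. So the residue field at $\Delta_{l+1}$ is still $T_{\Delta_{l+1}}$. By induction, all the chosen translates are algebraically independent over $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inequality}]
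We use induction on $\td_\Sigma(L/B)$. Replacing $(B,L)$ by $(B^+,\cl(B^+L))$, as in Lemma \ref{lem:completion}, does not increase $\td_\Sigma$ or decrease $\rk$. So we may assume that $B$ is spherically complete. Let $r:=\rk(L/B)$. If $r=0$, then $U=0$ and there is nothing to prove.

Otherwise choose $z$ in $L$ whose values form a basis of $vL/vB$, and put $T:=\cl(B,z)$. Then $vT=vL$. By Lemma \ref{lem:HB}(i), we may choose $W\supseteq U$. Let $u_1,\dots,u_s$ be a cut-orthogonal family in $U$ of the largest possible size, and put $X:=(U\cap T)+\sum Eu_i$. Proposition \ref{prop:free} gives a free tuple of length $\df(X)$. Apply Lemma \ref{lem:completion} to $T\subseteq L$ and this tuple. We obtain $T^+$ and $L^+:=\cl(T^+L)$ with
\[
\rk(L^+/T^+)\geq\df(X).
\]

Let $\pi^+$ be a contracting projection onto $\M(T^+)$, and put $u^+:=u-\pi^+u$. The space $U^+:=\{u^+:u\in U\}\subseteq\M(L^+)$ is new over $T^+$. By Lemma \ref{lem:completion}(i), the map $U\to U^+$ has kernel $U\cap T$, and
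\[
\cut(u)=\{\gamma\in vT:0<\gamma\leq\ell(u^+)\}\qquad(u\in U\setminus T).
\]
So an orthogonal family in $U^+$ lifts to a cut-orthogonal family in $U$. Hence $n(U^+)\leq s$, that is, $\df(U^+)\geq\dim(U/X)$. The induction hypothesis and \eqref{eq:defect} give
\begin{align*}
\td_\Sigma(L/B)-r&\geq\td_\Sigma(L^+/T^+)\geq\rk(L^+/T^+)+\df(U^+)\\
&\geq\df(X)+\dim(U/X)\geq\df(U).\qedhere
\end{align*}
\end{proof}

\section{Fewnomial bounds for fields with finite residue field}\label{sec:applications}

\subsection{Valuation vectors}

A \emph{rational affine subspace} of dimension $e$, in the $n$-th power of a divisible ordered group, is the solution set of $n-e$ independent linear equations with rational coefficients and arbitrary right-hand sides. Theorem \ref{main:2} is the case $e=0$ of the following.

\begin{theorem}\label{thm:tropical}
For every prime $p$ and all $n,m$ there is $N=N(p,n,m)$ with the following property. Let $Z$ be the set of roots of an $m$-sparse system in $n$ variables over an algebraically closed valued field of characteristic $p$, and let $0\leq e\leq n$. Then the valuation vectors of the points $x\in Z$ with $\dim_xZ\leq e$ lie in a union of at most $N$ rational affine subspaces of dimension $e$.
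\end{theorem}

We first compare difference transcendence degree with the dimension of internal varieties.

\begin{lemma}\label{lem:dimension}
Let $B$ be closed, and let $y$ be a point of an internal variety $Y$ defined by finitely many $\Sigma$-polynomials over $B$ with exponents in ${}^*\mathbb N$. Then $\dim_yY\geq\td_\Sigma(y/B)$.
\end{lemma}
\begin{proof}
Use Lemma \ref{lem:omega} with $G=\Sigma$ and $\Delta=\Gamma$. Choose a subtuple $t$ of $y$ such that $\dd t$ is a basis of $\Omega_B(y)$. Then $t$ is $\cl$-independent over $B$, of length $\td_\Sigma(y/B)$. We can write $y=\phi(t,g(y))$, where $\phi$ is rational over $B$ and $g(y)=(y^{p\sigma_1},\dots,y^{p\sigma_s})$ with all $\sigma_j\geq1$. Take the components of $\phi$ corresponding to $t$ to be the projections.

Let $\Gamma_0:=v\cl(B,y)$, let $\gamma>\Gamma_0$, and let $v(t'-t)\geq2\gamma$. Lemma \ref{lem:fixed} gives $y'=\phi(t',g(y'))$ with $v(y'-y)\geq\gamma$. The forms $\dd t'$ span $\Omega_B(y')$, so $\td_\Sigma(y'/B)\leq|t|$.

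Replacing $y$ by $y'$ changes any $\Sigma$-polynomial over $B$ by an element of value above $\Gamma_0$. So $t'$ is $\cl$-independent over $B$, and $v\cl(B,t')\subseteq\Gamma_0$. In particular $y'$ lies in $\cl(B,t')$. If a $\Sigma$-polynomial over $B$ vanishes at $y$, then at $y'$ it gives an element of $\cl(B,t')$ of value above $\Gamma_0$, which must be zero. Thus $y'\in Y$.

For large $\gamma$, the ball of radius $\gamma$ around $y$ meets only components of $Y$ that pass through $y$. Their projection to the $t$-coordinates contains a ball, so one of them has dimension at least $|t|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tropical}]
Suppose the theorem fails for some $p,n,m,e$. For each $i$, choose a system that needs more than $i$ subspaces. Extend its field to a field $K_i$ as in Section \ref{sec:background}, and take the ultraproduct. After increasing $m$, we may assume that the variables are among the monomials $x^{a_1},\dots,x^{a_m}$. The system then consists of at most $m$ linear equations in these monomials. Let $Z\subseteq(K^\times)^n$ be its internal set of roots. By saturation, it suffices to cover the relevant valuation vectors by countably many internal rational affine subspaces of dimension $e$.

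Let $\E\subseteq\sQ$ be a countable field that contains all exponents and is closed under $\beta\mapsto[\beta]$ for $\beta\neq0$. Put $\Sigma:=[\E^\times]$, so that $E\subseteq\E$. Identify $\M$ with the kernel of $v$ on $K^\times/\Bbbk^\times$. For a finite-dimensional $E$-subspace $X\subseteq K^\times/\Bbbk^\times$, let $B_X$ be the closed field it generates, and put
\[
\delta(X):=\td_\Sigma(B_X/\Bbbk)-\dim_EX+\dim_\E\E X-\dim_\E\E\,vX.
\]

We claim that $\delta(X)\geq0$. Let $U:=X\cap\M$. Theorem \ref{thm:inequality} over $\Bbbk$ gives
\[
\td_\Sigma(B_X/\Bbbk)\geq\dim_EvX+\df(U)=\dim_EX-n(U).
\]
An orthogonal family in $U$ is $\E$-independent, because $\E$ and $E$ have the same value group and residue field. So $n(U)\leq\dim_\E(\E X\cap\M)=\dim_\E\E X-\dim_\E\E\,vX$. This proves the claim.

Among the spaces containing the classes of the non-zero coefficients of the system, choose $X$ with $\delta(X)$ least. Let $x\in Z$ have $\dim_xZ\leq e$. Put $y:=(x^{a_1},\dots,x^{a_m})$, and let $X'$ be spanned by $X$ and the classes of the $y_j$.

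Take a basis of the space of $\nu\in E^m$ with $y^\nu\in X$, scaled to have entries in $\Z[\sigma:\sigma\geq1]$. The equations $\mathbf Y^\nu=y^\nu$ define an internal coset of a subgroup of $\mathbb G_m^m$. Let $S$ be its reduced component through $y$. Define $S'\subseteq S$ in the same way from the $\nu\in\E^m$ with $y^\nu\in\E X$, scaled to have entries in ${}^*\Z$. Then
\[
\dim S=\dim_E(X'/X),\qquad\dim S'=\dim_\E(\E X'/\E X).
\]
Let $Y\subseteq S$ be cut out by the linear equations of the system. By Lemma \ref{lem:dimension}, $\dim_yY\geq\td_\Sigma(B_{X'}/B_X)$.

The coset $S'$ lies in the image of the embedding $x\mapsto(x^{a_j})_j$. So $Y\cap S'$ lies in the image of $Z$. The dimension inequality for intersections in the smooth variety $S$ gives
\begin{align*}
e&\geq\dim_yY+\dim S'-\dim S\\
&\geq\delta(X')-\delta(X)+\dim_\E(\E\,vX'/\E\,vX)\ \geq\ \dim_\E(\E\,vX'/\E\,vX).
\end{align*}
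Hence the valuation vector of $x$ satisfies $n-e$ independent linear equations with coefficients in $\E$ and right-hand sides in $\E\,vX$. There are only countably many such systems of equations.
\end{proof}

\subsection{Root bounds}

\begin{theorem}\label{thm:roots}
Let $F$ be a field of characteristic $p$ that has a valuation with residue field $\F_q$. An $m$-sparse system in $n$ variables over $F$ has at most $q^{nN}$ isolated roots in $F^n$, where $N=N(p,n+1,m+3)$.
\end{theorem}
\begin{proof}
Let $A\subseteq F$ be the finite set of $i$-th coordinates of these roots, and fix $a\in A$. Add a variable $x_{n+1}$ and the equation $x_{n+1}=x_i-a$. Each isolated root with $x_i\neq a$ gives an isolated root of the new system, which is $(m+3)$-sparse. By Theorem \ref{thm:tropical}, $v(b-a)$ takes at most $N$ values as $b$ ranges over $A\setminus\{a\}$.

A finite subset of $F$ with this property at every point has at most $q^N$ elements, by induction on $N$. Indeed, suppose it has at least two elements, and let $\gamma$ be the least value of a difference. The relation $v(a-b)>\gamma$ has at most $q$ classes. Each point is at distance $\gamma$ from a point of another class, so each class has the property with $N-1$ in place of $N$.

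Thus each of the $n$ coordinates takes at most $q^N$ values.
\end{proof}

A polynomial in $F[x]$ has \emph{additive complexity} at most $s$ if it can be built from $x$ and constants using at most $s$ additions and any number of multiplications. The standard reduction to sparse systems gives the following.

\begin{corollary}
For $F$ as in Theorem \ref{thm:roots}, a non-zero $f\in F[x]$ of additive complexity at most $s$ has at most $q^{C(p,s)}$ zeros in $F$.
\end{corollary}
\begin{proof}
Let $g_1,\dots,g_s$ be the results of the additions, omitting any that vanish identically. Each $g_j$ is a sum of two terms in $x,g_1,\dots,g_{j-1}$, and $f$ is a single term in $x,g_1,\dots,g_s$. For a non-zero zero $a$ of $f$, let $j$ be least with $g_j(a)=0$. Then $(a,g_1(a),\dots,g_{j-1}(a))$ is a root of the $3j$-sparse system that defines $g_1,\dots,g_{j-1}$ and says $g_j=0$. This system has finitely many roots over the algebraic closure. Apply Theorem \ref{thm:roots} and sum over $j$.
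\end{proof}

\end{document}
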